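\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wb}{\overline{\mathcal{W}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title{A Wolff inequality for the parabolic $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-sided estimate for the $p$-parabolic energy of a positive measure on $\R^{n+1}$ in terms of the masses of cylinders, for all $n\geq1$ and $1<p<\infty$. This is the parabolic counterpart of Wolff's inequality. The formula has two terms: one measures concentration, and the other measures spreading in time. As consequences, we obtain a metric description of the $p$-parabolic capacity of an arbitrary compact set, and a necessary and sufficient condition for the parabolic $p$-Laplace equation with positive measure data to have a solution of finite energy. The degenerate, singular and subcritical ranges of $p$ are all covered.
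\end{abstract}

\maketitle

\section{Introduction}

In 1983, L. I. Hedberg and T. H. Wolff \cite{HW} published the estimate now known as Wolff's inequality. Let $1<p\leq n$, $q=p/(p-1)$ and $Q_r(x)=x+[0,r)^n$. One form of their result says that every positive measure $\nu$ on $\R^n$ satisfies
\begin{equation}\label{wolff}
\|\nu\|^q_{W^{-1,q}(\R^n)}\sim\int_0^1\int_{\R^n}\left(\frac{\nu(Q_r(x))}{r^{n-1}}\right)^q dx\,\frac{dr}{r}.
\end{equation}
It can also be derived from an earlier theorem of B. Muckenhoupt and R. Wheeden \cite{MW}. Inequality \eqref{wolff} reduces questions about $p$-capacity to questions about the masses of cubes, and much of nonlinear potential theory rests on it (see \cite{AH}). The corresponding pointwise theory for the $p$-Laplacian is due to T. Kilpel\"ainen and J. Mal\'y \cite{KM}.

\smallskip

Our subject is the same problem for the operator $\partial_t-\Delta_p$. From now on $n\geq1$, $1<p<\infty$ and $q=p/(p-1)$. Let $V=L^p(\R;W^{1,p}(\R^n))$, with
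\[
\|u\|_V^p=\int_{\R^{n+1}}\big(|u|^p+|\nabla u|^p\big)\,dx\,dt.
\]
The operators $\nabla$ and $\dv$ act on $x$ only. For $f$ in the dual space $V'$, the number $\|f\|_{V'}^q$ is the minimum of $\int(|F_0|^q+|F|^q)$ over all representations $f=F_0+\dv F$.

\begin{defn}
The \emph{$p$-parabolic capacity} of a compact set $E\subset\R^{n+1}$ is
\[
\capa_p(E)=\inf\big\{\|\varphi\|_V^p+\|\varphi_t\|_{V'}^q:\ \varphi\in C_c^\infty(\R^{n+1}),\ \varphi\geq\one_E\big\}.
\]
The \emph{energy} of a positive Radon measure $\mu$ on $\R^{n+1}$ is the dual quantity
\[
\E(\mu)=\inf\big\{\|u\|_V^p+\|f\|_{V'}^q:\ u\in V,\ f\in V',\ \mu=u_t+f\big\}\in[0,\infty].
\]
\end{defn}

Capacities of this type were introduced by M. Pierre \cite{Pi} for $p=2$ and by J. Droniou, A. Porretta and A. Prignet \cite{DPP} for general $p$. J. Kinnunen, R. Korte, T. Kuusi and M. Parviainen \cite{KKKP} defined a capacity through the equation itself. B. Avelin, Kuusi and Parviainen \cite{AKP} related the two notions for $p\geq2$, and K. Moring and C. Scheven \cite{MS} treated all $p>1$. These papers work in bounded cylinders; see Remark \ref{rem:local}.

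\smallskip

What is missing from this theory is a counterpart of \eqref{wolff}. Parabolic Hausdorff measures give necessary conditions and sufficient conditions for a set to be polar, but these do not coincide (see \cite{TW,AS,MS}). V. Liskevich, I. I. Skrypnik and Z. Sobol \cite{LSS} bounded solutions from above, for $p\geq2$, by a potential which adds up normalized masses of intrinsic cylinders over all dyadic radii. This is the earlier result closest to ours. A sum of that kind cannot be comparable to the energy. Indeed, Lebesgue measure on $[0,1]^n\times\{0\}$ has finite energy, while its normalized masses are the same at every small radius. For gradient estimates by potentials we refer to \cite{KuM}, and for the recent Wiener criterion to \cite{AP}. We know of no earlier two-sided description of $\E$ or $\capa_p$ by masses of cylinders when $p\neq2$.

\smallskip

We give such a description for every $p$. It uses the intrinsic cylinders of DiBenedetto \cite{DB}.

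\begin{defn}\label{def:W}
For $\lambda>0$ and $0<r\leq1$, put $T=r^p\lambda^{2-p}$ and
\[
a^-(x,t)=\frac{\mu\big(Q_r(x)\times[t-T,t)\big)}{r^n},\qquad
a^+(x,t)=\frac{\mu\big(Q_r(x)\times[t,t+T)\big)}{r^n}.
\]
Let
\begin{align*}
X_\mu(\lambda,r)&=\frac1T\int_{\{a^+>\lambda\}}a^+\,dx\,dt,\\
D_\mu(\lambda,r)&=\frac1T\int_{\{\max(a^-,a^+)>\lambda\}}\min\{a^-,a^+,\lambda\}\,dx\,dt.
\end{align*}
The \emph{parabolic Wolff energy} of $\mu$ is
\begin{equation}\label{defW}
\W(\mu)=\int_0^\infty\left(\sup_{0<r\leq1}X_\mu(\lambda,r)+\int_0^1D_\mu(\lambda,r)\,\frac{dr}{r}\right)d\lambda.
\end{equation}
\end{defn}

The term $X_\mu$ records the mass in cylinders of density greater than $\lambda$, and it is \emph{not} summed over the radii. The term $D_\mu$ is summed over the radii, but it only sees cylinders with mass both before and after the time $t$. Clearly $\W$ is increasing in $\mu$. Here and below, implied constants depend only on $n$ and $p$.

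\begin{thm}\label{main}
Let $n\geq1$ and $1<p<\infty$. For every positive Radon measure $\mu$ on $\R^{n+1}$,
\[
\E(\mu)\sim\W(\mu).
\]
\end{thm}

The next two theorems are consequences of Theorem \ref{main}.

\begin{thm}\label{thm:cap}
For every compact set $E\subset\R^{n+1}$,
\[
\capa_p(E)\sim\sup\big\{\mu(E):\ \mu\geq0,\ \operatorname{supp}\mu\subset E,\ \W(\mu)\leq\mu(E)\big\}.
\]
Moreover, $\capa_p(E)>0$ if and only if $E$ carries a nonzero positive measure with $\W(\mu)<\infty$.
\end{thm}

\begin{thm}\label{thm:pde}
Let $\mu$ be a positive Radon measure. The equation
\begin{equation}\label{pde}
u_t-\dv(|\nabla u|^{p-2}\nabla u)+|u|^{p-2}u=\mu\quad\text{in }\R^{n+1}
\end{equation}
has a distributional solution $u\in V$ if and only if $\W(\mu)<\infty$. This solution is unique, and $\|u\|_V^p\sim\W(\mu)$.
\end{thm}

\begin{remark}
Two examples explain the two terms in \eqref{defW}. If $\mu=\nu\otimes dt$, then $a^\pm=Tr^{-n}\nu(Q_r(x))$. Integrating in $\lambda$, we find that the $D$ term, per unit time, is exactly $1/p$ times the right side of \eqref{wolff}. If instead $\mu=f\,dx\otimes\delta_0$, then $D_\mu=0$ and $\W(\mu)\sim\|f\|_{L^2}^2$, which is the energy of the initial value problem.
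\end{remark}

\begin{remark}\label{rem:local}
Let $\Omega\subset\R^n$ be bounded and open, and let $\Omega'\Subset\Omega$. For sets and measures in $\Omega'\times\R$, replacing $V$ by $L^p(\R;W_0^{1,p}(\Omega))$ changes $\capa_p$ and $\E$ by factors depending only on $n,p,\Omega,\Omega'$. This follows by multiplying by a cutoff in $x$ and using the Poincar\'e inequality. Our estimates concern energies; we make no pointwise claim about solutions.
\end{remark}

The proof of Theorem \ref{main} uses no Harnack inequality, which is why the range $p\leq2n/(n+1)$ needs no separate treatment. We compare averages over consecutive dyadic generations of cubes by a scaled Poincar\'e inequality, and telescope. This standard device is used for critical Hardy inequalities in \cite{NS,ARS}. The quantity that we telescope is the mass in excess of the level $\lambda$. It increases when a cylinder is divided in space and decreases when the cylinder is divided in time. Hence oscillation in space and spreading in time control each other. We also average over random dyadic grids, as in \cite{NTV}.

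\smallskip

Section \ref{sec:prelim} fixes notation and proves two local lemmas. Section \ref{sec:pack} contains the telescoping identity and the packing estimates, which involve only the measure. The three theorems are proved in Section \ref{sec:proof}. An approximation argument and an integration by parts are postponed to Section \ref{sec:app}.

\section{Notation and Preliminaries}\label{sec:prelim}

We fix the constants
\[
\sigma=\min\{p,q\},\quad N=\max\{p,q\},\quad P=\lceil p\rceil,\quad B=2^{P+2},
\]
\[
\alpha=2^{-n-2},\quad k_1=n+3,\quad \beta=2^{-nk_1-4}\alpha.
\]
From the definition of the energy,
\begin{equation}\label{scale}
\E(b\mu)\leq\max\{b^p,b^q\}\,\E(\mu),\qquad b>0.
\end{equation}
In this section and the next, $\mu$ is a finite positive measure with compact support. We write
\[
\Wb=\W(A\mu),
\]
where $A=A(n,p)\geq1$ may be increased finitely many times. The letter $\gamma$ denotes a small positive exponent depending only on $n$ and $p$.

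\smallskip

{\bf Cells.} For $j\in\mathbb Z$ and an integer $k\geq0$, set
\[
\lambda=2^j,\qquad r=2^{-k},\qquad g=\lambda/r,\qquad T=T_{j,k}=2^{\lfloor j(2-p)-kp\rfloor}.
\]
We call $j$ the level and $k$ the generation. We have
\begin{equation}\label{geom}
\lambda^2\sim g^pT,\qquad 2\leq T_{j,k}/T_{j,k+1}\leq2^P,\qquad T_{j-1,k+1}=T_{j,k}/4.
\end{equation}
For $x\in\R^n$, let $\rho=\rho_{k,x}$ be the measure on $\R$ given by
\[
\rho(I)=r^{-n}\mu(Q_r(x)\times I).
\]
A \emph{cell} is a quadruple $R=(j,k,x,I)$ with $I=[t,t+T_{j,k})$. The letters $\lambda,r,g,T,\rho$ always refer to the cell under discussion. We put
\[
a(R)=\rho(I)/\lambda,\qquad I^*=[t-BT,\,t+T+BT).
\]
The cell is \emph{heavy} if $a(R)>\alpha$.

\smallskip

{\bf Random grids.} Let $\mathcal I$ be the grid of intervals $2^m([0,1)+l)+\sum_{i<m}2^i\xi_i$, $m,l\in\mathbb Z$, where the $\xi_i$ are independent and uniform on $\{0,1\}$. Its partition of any given length is uniformly translated. Given that partition, the position of an interval inside any of its ancestors is uniformly distributed. A cell with $I\in\mathcal I$ is a \emph{grid cell}. For a nonnegative function $G$ of cells, we write
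\begin{equation}\label{star}
\ssum_R G(R)=\mathbb E\sum_{j,k}\int_{\R^n}\sum_{\substack{I\in\mathcal I\\|I|=T}}G(j,k,x,I)\,dx
=\sum_{j,k}\frac1T\int G\big(j,k,x,[t,t+T)\big)\,dx\,dt.
\end{equation}

{\bf Spreading in time.} Given $(j,k,x)$, let $\rho^-(t)=\rho([t-BT,t))$, $\rho^+(t)=\rho([t,t+BT))$ and
\[
m(t)=m_{j,k,x}(t)=\min\{\rho^-(t),\rho^+(t),\lambda\}\,\one_{\{\max(\rho^-(t),\rho^+(t))>\beta\lambda\}}.
\]
For a cell with $I=[t,t+T)$, put
\[
s(R)=\lambda\Big(m(t)+m(t+T)+\fint_I m\Big).
\]
Our first lemma says that $s(R)$ detects both the mass just outside a heavy cell and the spreading of mass inside it.

\begin{lemma}\label{lem:s}
If $R$ is heavy, then
\begin{align}
\lambda\min\{\lambda,\rho(I^*\setminus I)\}&\lesssim s(R),\label{outside}\\
\min\big\{\rho(I\cap(-\infty,t')),\ \rho(I\cap[t',\infty)),\ \lambda\big\}&\leq m(t'),\qquad t'\in I.\label{inside}
\end{align}
\end{lemma}

\begin{proof}
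At the left endpoint $t$ we have $\rho^+(t)>\alpha\lambda$, so $m(t)\geq\min\{\rho^-(t),\alpha\lambda\}$. The right endpoint is symmetric, and \eqref{outside} follows. For $t'\in I$, one of $\rho^\pm(t')$ exceeds $\alpha\lambda/2>\beta\lambda$. This gives \eqref{inside}.
\end{proof}

{\bf Coefficients.} Let $w$ be a smooth function, let $Q=Q_r(x)$, and let $Q^e=Q_{r/2}(x+re/2)$, $e\in\{0,1\}^n$, be its children. The \emph{coefficient pairs} $(c,\omega)$ at $(k,x)$ are
\[
c^e(t)=\fint_{Q^e}w(\cdot,t)-\fint_Qw(\cdot,t),\qquad \omega^e=\rho_{k+1,x+re/2}-\rho_{k,x}.
\]
For $k=0$ we include the additional pair $c(t)=\fint_Qw(\cdot,t)$, $\omega=\rho$. Note that $\sum_e\omega^e=0$, and that always $|\omega|\leq2^n\rho$.

The following lemma bounds all the coefficients by a single integrable function.

\begin{lemma}\label{lem:coef}
Let $w,F_0,F$ be smooth, and suppose that $w_t=F_0+\dv F+\vartheta\mu$, where either $\vartheta=0$, or $\vartheta=1$ and $\mu$ is smooth. Assume that
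\[
H=|w|^p+|\nabla w|^p+|F_0|^q+|F|^q\in L^1(\R^{n+1}).
\]
Then there is $h\geq0$ with $\int h\lesssim\int H$ and the following properties. For each coefficient pair, the function $f=c'-\vartheta\omega$ satisfies, for a.e.\ $(x,t)$,
\begin{equation}\label{pointwise}
|c(t)|\lesssim r\,h(x,t)^{1/p},\qquad |f(t)|\lesssim r^{-1}\sum_vh(x+rv,t)^{1/q},
\end{equation}
where $v$ runs over $\{0,\frac12,1\}^n$. Moreover, if
\[
K(R)=g^{-p}\max_v\operatorname*{ess\,inf}_{t\in I}h(x+rv,t),
\]
then for a.e.\ $x$ and every cell $R$ over $(k,x)$,
\begin{equation}\label{averaged}
\fint_{I^*}|c|\lesssim\lambda K(R)^{1/p},\qquad\int_{I^*}|f|\lesssim\lambda K(R)^{1/q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $M_1,\dots,M_n,M_t$ be the uncentered one-dimensional maximal operators in the separate variables. Define
\[
h_0=\big(M_1\cdots M_n(H^{1/\sigma})\big)^\sigma,\qquad h=\big(M_t(h_0^{1/\sigma})\big)^\sigma.
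\]
Then $h\geq h_0$ a.e., and $\int h\lesssim\int H$ because $\sigma>1$.

By the Poincar\'e inequality, $|c^e|\lesssim r\fint_Q|\nabla w|$. By the divergence theorem, $|f|$ is bounded by $C\fint_Q|F_0|$ plus $C/r$ times a sum of averages of $|F|$ over faces of $Q$ and $Q^e$. Each such face lies in an $(n-1)$-dimensional cube of side $r$ containing one of the points $x+rv$. Since $\sigma\leq p,q$, Jensen's inequality gives \eqref{pointwise} with $h_0$ in place of $h$. The additional pair is treated in the same way, using $r=1$ and $|w|^p\leq H$.

Now average over $I^*$. We have $\fint_{I^*}h_0^{1/\sigma}\leq h^{1/\sigma}$ at every time in $I$. Jensen's inequality and $Tg^{p-1}/r\sim\lambda$ give \eqref{averaged}.
\end{proof}

\section{Telescoping and packing estimates}\label{sec:pack}

This section concerns only the measure $\mu$. We shall use the following elementary observation: if $b\leq b_1+\dots+b_L$ with $b_i\geq0$, then
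\begin{equation}\label{cover}
b\,\one_{\{b>y\}}\leq L\sum_ib_i\one_{\{b_i>y/L\}}.
\end{equation}
Cover a cylinder by boundedly many translates of a cylinder of comparable dimensions. Then \eqref{cover} shows that integrals of the type $X_\mu$ with comparable radii, durations and thresholds bound one another, after $\mu$ is multiplied by a constant.

The first lemma shows that the total spreading is controlled by the Wolff energy.

\begin{lemma}\label{lem:spread}
We have
\[
\ssum_Rs(R)=3\sum_{j,k}\frac\lambda T\int m_{j,k,x}(t)\,dx\,dt\lesssim\Wb.
\]
\end{lemma}

\begin{proof}
The equality follows from \eqref{star}. Choose $k_0=k_0(n,p)$ so large that $(r')^py^{2-p}\geq BT$ whenever $y\in[\lambda,2\lambda]$ and $r'\in[2^{k_0-1}r,2^{k_0}r]$. Let $k\geq k_0$, so that $r'\leq1$. If $A\geq2^{nk_0+1}/\beta$, the functions $a^\pm$ associated with $A\mu$, $y$ and $r'$ satisfy $a^\pm\geq2\rho^\pm/\beta$. Hence
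\[
\frac1T\int m\,dx\,dt\lesssim D_{A\mu}(y,r').
\]
Integrate against $dy\,dr'/r'$ and sum over $j$ and $k\geq k_0$. For each $k<k_0$, the observation \eqref{cover} gives $T^{-1}\int m\lesssim X_{A\mu}(y,r)$ for $y\in[\lambda,2\lambda]$. Integrating in $y$ and summing over $j$ completes the proof.
\end{proof}

For $y,S>0$, define the excess mass
\[
Z_y(k,S)=\frac1S\int\big(\rho_{k,x}([t,t+S))-y\big)_+\,dx\,dt.
\]
By convexity, $Z_y(k+1,S)\geq Z_y(k,S)$. Also,
\begin{equation}\label{split}
Z_y(k,2S)-Z_y(k,S)=\frac1{2S}\int\Psi_y\big(\rho_{k,x}([t-S,t)),\rho_{k,x}([t,t+S))\big)\,dx\,dt,
\end{equation}
where $\Psi_y(a,b)=(a+b-y)_+-(a-y)_+-(b-y)_+$. We have $0\leq\Psi_y\leq\min\{a,b,y\}$. The first inequality is an equality if $a+b\leq y$, and the second is an equality if $\max\{a,b\}\geq y$. Therefore the quantities
\begin{align*}
\delta_{j,k}(y)&=Z_y(k+1,T_{j,k})-Z_y(k,T_{j,k}),\\
\tau_{j,k}(y)&=Z_y(k+1,T_{j,k})-Z_y(k+1,T_{j,k+1})
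\end{align*}
are nonnegative, and they satisfy the telescoping identity
\begin{equation}\label{telescope}
Z_y(0,T_{j,0})+\sum_{k<l}\delta_{j,k}(y)=Z_y(l,T_{j,l})+\sum_{k<l}\tau_{j,k}(y).
\end{equation}
Let $S_j(y)$ be the increasing limit of this expression as $l\to\infty$, and put
\[
\mathcal S(\mu)=\sum_j\int_{2^j}^{2^{j+1}}S_j(y)\,dy.
\]
The next lemma identifies $\mathcal S$ with $\W$, up to multiplication of the measure by constants.

\begin{lemma}\label{lem:tele}
We have $\mathcal S(\mu)\lesssim\W(A\mu)$ and $\W(\mu)\lesssim\mathcal S(A\mu)$. Moreover, with $\theta=\min\{4\beta,2^{-n-P-1}\}$,
\begin{equation}\label{wide}
\sum_j\int_{\theta2^j}^{2^j/\theta}S_j(y)\,dy\lesssim\Wb,
\end{equation}
and, taking the maximum over the coefficient pairs,
\begin{equation}\label{variance}
\ssum_R\max_\omega|\omega(I)|^2\,\one_{\{1<a(R)\leq2^{P+1}\}}\lesssim\Wb.
\end{equation}
\end{lemma}

\begin{proof}
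Let $y\in[2^j,2^{j+1}]$. The number $\tau_{j,k}(y)$ is a sum of at most $P$ expressions \eqref{split} of generation $k+1$. In each of them $S\sim T_{j,k+1}$ and $\Psi_y\leq2m_{j,k+1,x}$. Also, $Z_y(l,T_{j,l})\lesssim\sup_rX_{A\mu}(y,r)$ by \eqref{cover}. Lemma \ref{lem:spread} and the right side of \eqref{telescope} give $\mathcal S(\mu)\lesssim\Wb$.

Conversely, \eqref{cover} and the inequality $b\one_{\{b>y\}}\leq(2b-y)_+$ bound each $X_\mu(y,r)$ by a multiple of some $Z_y(l,T_{j,l})\leq S_j(y)$, computed for $A\mu$. Next, fix $k_0$ large and let $2^{-k-k_0-1}<r\leq2^{-k-k_0}$ with $k\geq1$. Then $r^py^{2-p}\leq T_{j,k}$. Computing the right sides for $A\mu$, we get from \eqref{split}
\[
D_\mu(y,r)\lesssim Z_y(k,2T_{j,k})-Z_y(k,T_{j,k})\leq\tau_{j,k-1}(y).
\]
For $r>2^{-k_0-1}$ we use $D_\mu\leq2X_\mu$. Thus $\W(\mu)\lesssim\mathcal S(A\mu)$.

Applying the first estimate to finitely many multiples $2^i\mu$ gives \eqref{wide}. Finally, the convex function
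\[
\widetilde\Phi(b)=\int_{\theta\lambda}^{\lambda/\theta}(b-y)_+\,dy
\]
has second derivative $1$ on $(\lambda/2,2^{n+P+1}\lambda)$. If $1<a(R)\leq2^{P+1}$, Taylor's formula and $\sum_e\omega^e=0$ give
\[
\max_e|\omega^e(I)|^2\lesssim2^{-n}\sum_e\widetilde\Phi\big(\rho(I)+\omega^e(I)\big)-\widetilde\Phi(\rho(I)),
\]
and also $\rho(I)^2\lesssim\widetilde\Phi(\rho(I))$. The right side of the display is nonnegative for every cell, and its $\sum^*$ equals $\sum_{j,k}\int_{\theta\lambda}^{\lambda/\theta}\delta_{j,k}(y)\,dy$. The additional pair for $k=0$ corresponds to $Z_y(0,T_{j,0})$ in the same way. Hence \eqref{variance} follows from \eqref{wide}.
\end{proof}

The following lemma shows that spreading far above the level $\lambda$ makes only a small contribution at that level.

\begin{lemma}\label{lem:fork}
For an integer $M\geq0$, let $Y^M_{j,k}=\{(x,t):\min\{\rho^-(t),\rho^+(t)\}>2^M\lambda\}$. Then
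\[
\sum_j\sum_{k\geq M}g^p\,|Y_{j,k}^M|\lesssim2^{-\gamma M}\Wb.
\]
\end{lemma}

\begin{proof}
Let $d=\lfloor M/(nP+P+1)\rfloor$, $j'=j+(P+1)d$ and $k'=k-Pd\geq0$. Denote the corresponding parameters by $\lambda',g',T'$. Then $g'=2^dg$, and $T'\geq T$ because $(P+1)(2-p)+Pp>0$. On $Y^M_{j,k}$, both one-sided masses for $(j',k',x)$ exceed $2^{M-nPd}\lambda\geq\lambda'$. So $m_{j',k',x}=\lambda'$ there, and
\[
2^{pd}g^p|Y^M_{j,k}|\lesssim\frac{\lambda'}{T'}\int m_{j',k',x}\,dx\,dt.
\]
Sum, and apply Lemma \ref{lem:spread}.
\end{proof}

We now come to the main packing estimate. Apart from a small error, cells of moderate density with a common value of $g$ have bounded overlap.

\begin{lemma}\label{lem:moderate}
Let $0\leq h\in L^1(\R^{n+1})$, $\kappa>0$, $v\in[0,1]^n$ and $v_0\in[0,1]$. For every integer $M\geq1$, writing $I=[t,t+T)$,
\[
\ssum_R\lambda^2\,\one_{\{\alpha<a(R)\leq2^M\}}\,\one_{\{h(x+rv,\,t+Tv_0)>\kappa g^p\}}\lesssim\frac M\kappa\int h+2^{-\gamma M}\Wb.
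\]
\end{lemma}

\begin{proof}
Call a cell \emph{moderate} if $\alpha<a(R)\leq2^M$, and let $L=M+\log_2(1/\beta)$. For $\ell\geq L$, let $R^{(\ell)}$ be the rectangle obtained by extending $Q_r(x)\times I$ on each side, by $2^\ell r$ in space and by $4^\ell T$ in time. A moderate cell is \emph{$\ell$-exceptional} if
\[
k\geq\ell+k_1\qquad\text{and}\qquad\mu(R^{(\ell)})>\alpha\,2^\ell\lambda\,(2^\ell r)^n.
\]

Fix $g$ and a point $z$. In each generation there is exactly one cell with this value of $g$ and with $(x+rv,t+Tv_0)=z$. Suppose that two of these cells, of generations $k$ and $k-\ell\geq k_1$, are moderate, and that $\ell\geq L$. By \eqref{geom}, the first is then $\ell$-exceptional. Hence at most $L+k_1$ of the cells are moderate without being exceptional for any $\ell\geq L$. By \eqref{star}, the nonexceptional cells contribute at most
\[
C(L+k_1)\sum_gg^p\,|\{h>\kappa g^p\}|\lesssim\frac M\kappa\int h.
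\]
It remains to prove that, for each $\ell\geq L$,
\begin{equation}\label{exc}
\ssum_R\lambda^2\one_{\{R\text{ is $\ell$-exceptional}\}}\lesssim\big(2^{-\ell(p-1)}+\ell2^{-\ell}\big)\Wb.
\end{equation}

Introduce independent random dyadic grids in the space variables as well. Let $\mathcal D_{j,k}$ be the family of grid boxes $Q\times I$ with side $2^{-k}$ and duration $T_{j,k}$. Identifying boxes with cells, the left side of \eqref{exc} is $\mathbb E\sum\lambda^2|Q|$, the sum being over the $\ell$-exceptional boxes.

For such a box $R\in\mathcal D_{j,k}$, put $J=j+\ell$ and $\Lambda=2^J$. Let $U=Q_U\times I_U$ be the box of $\mathcal D_{J,k-\ell-k_1}$ containing $R$. It has side $2^{\ell+k_1}r$ and duration at least $2^{k_1}4^\ell T$. Given $\mathcal D_{j,k}$, the probability that $R^{(\ell)}\not\subset U$ is at most $2(n+1)2^{-k_1}\leq1/2$. At the cost of a factor $2$, we may therefore sum only over those $R$ for which
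\begin{equation}\label{Uheavy}
\mu(U)>\alpha2^{-nk_1}\Lambda|Q_U|=16\beta\Lambda|Q_U|.
\end{equation}
Call a box of $\mathcal D_{J,k}$ \emph{light} if its mass is at most $4\beta\Lambda|Q|$.

\smallskip

\emph{Case 1: some box of $\mathcal D_{J,k}$ meeting $R$ is not light.} Since $\rho(I)\leq2^M\lambda\leq\beta\Lambda$, this box strictly contains $R$. Its time interval has $\rho$-mass greater than $\beta\Lambda$ on one side of $I$. At the corresponding endpoint of $I$ we have $m_{J,k,x}\geq\alpha\lambda$. By \eqref{star}, these boxes contribute at most
\[
C\sum_{j,k}\frac\lambda{T_{j,k}}\int m_{J,k,x}\,dx\,dt.
\]
Since $\lambda/T_{j,k}\sim2^{-\ell(p-1)}\Lambda/T_{J,k}$, Lemma \ref{lem:spread} gives the first term of \eqref{exc}.

\smallskip

\emph{Case 2: $R$ is covered by light boxes.} Pass from $U$ to its descendants $U'\in\mathcal D_{J,k}$ one generation at a time, dividing first in space and then in time. Follow the sum of $(\mu(Q'\times I')-y|Q'|)_+$ over the current boxes $Q'\times I'$. Let $\delta^U(y)\geq0$ be its total increase in the space steps, and $\tau^U(y)\geq0$ its total decrease in the time steps. For $y\leq16\beta\Lambda$, conservation of mass and \eqref{Uheavy} give
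\[
\sum_{U'}\min\{\mu(U'),y|Q|\}=y|Q_U|-\delta^U(y)+\tau^U(y).
\]
Let $y\in[8\beta\Lambda,16\beta\Lambda]$, and subtract this identity from twice the identity for $y/2$. Every term on the left is then nonnegative, and equals $\mu(U')$ if $U'$ is light. Thus
\[
\sum_{U'\text{ light}}\mu(U')\leq\delta^U(y)+2\tau^U(y/2).
\]
The expected sum of $\delta^U(y)$ over all $U\in\mathcal D_{J,k-\ell-k_1}$ is $\sum_{k-\ell-k_1\leq i<k}\delta_{J,i}(y)$, and likewise for $\tau$. Also, $\lambda^2|Q|\leq\alpha^{-1}2^{-\ell}\Lambda\mu(R)$. Average in $y$ and sum over $j$ and $k$. The boxes of Case 2 contribute at most
\[
C(\ell+k_1)2^{-\ell}\sum_J\int_{4\beta2^J}^{16\beta2^J}S_J(y)\,dy\lesssim\ell2^{-\ell}\Wb,
\]
by \eqref{wide}. This proves \eqref{exc}. Summing over $\ell\geq L$ finishes the proof.
\end{proof}

The last lemma of this section removes the upper bound on the density, provided that $h$ is large on the whole time interval.

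\begin{lemma}\label{lem:heavy}
Let $0\leq h\in L^1(\R^{n+1})$, and define $K(R)$ from $h$ as in Lemma \ref{lem:coef}. For $\kappa>0$ and every integer $M\geq n+2$,
\[
\ssum_R\lambda^2\,\one_{\{a(R)>\alpha\}}\,\one_{\{K(R)>\kappa\}}\lesssim\frac M\kappa\int h+2^{-\gamma M}\Wb.
\]
\end{lemma}

\begin{proof}
It suffices to fix $v$ and count the heavy grid cells for which $h(x+rv,\cdot)>\kappa g^p$ a.e.\ on $I$. Call cells with the latter property \emph{bad}.

Fix the grid, the value of $g$ and the point $\bar x=x+rv$. By \eqref{geom}, the corresponding cells form a forest. The four children of a cell have level $j-1$ and generation $k+1$, and their intervals are the quarters of $I$. The cube of a child lies in the cube of its parent, so
\begin{equation}\label{child}
a(\text{child})\leq2^{n+1}a(\text{parent}).
\end{equation}
Children of bad cells are bad. In the sum to be estimated, each cell has weight $\lambda^2\sim g^p|I|$, and we sum over $g$, integrate in $\bar x$ and take the expectation.

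The bad cells of any one generation have total weight $\lesssim\kappa^{-1}\int h$. The same bound holds for all bad cells whose parent is not bad, since their intervals are disjoint. The bad cells with $\alpha<a(R)\leq2^{M+n+1}$ satisfy the required estimate by Lemma \ref{lem:moderate}, integrated in $v_0$.

Let $\mathcal F$ be the family of bad cells with $a(R)>2^M$ and $k\geq M$, and let $b_k<\infty$ be the total weight of its $k$th generation. By \eqref{child}, the preceding paragraph covers the members of $\mathcal F$ whose parent is not in $\mathcal F$.

Suppose that $R\in\mathcal F$ has at least three children in $\mathcal F$. Two of their intervals are then separated by a quarter of $I$, and each has $\rho$-mass greater than $2^{M-n-1}\lambda$. So $(x,t')\in Y_{j,k}^{M-n-1}$ for all $t'$ in that quarter. By Lemma \ref{lem:fork}, such cells, and hence their children, have total weight $\lesssim2^{-\gamma M}\Wb$.

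For every other $R\in\mathcal F$, the children in $\mathcal F$ occupy at most half of $I$. Therefore $b_{k+1}\leq b_k/2+e_{k+1}$, where $b_M+\sum_ke_k$ obeys the required bound. Summation over $k$ proves the lemma.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of the upper bound in Theorem \ref{main}}

We first show that
\begin{equation}\label{upper}
\left|\int\varphi\,d\mu\right|\lesssim\|\varphi\|_V^p+\|\varphi_t\|_{V'}^q+\W(A\mu),\qquad\varphi\in C_c^\infty(\R^{n+1}).
\end{equation}
Since $\W$ is increasing, we may assume that $\mu$ has compact support. Take an optimal representation $\varphi_t=F_0+\dv F$. By mollification, we may assume that $F_0$ and $F$ are smooth. Apply Lemma \ref{lem:coef} with $w=\varphi$ and $\vartheta=0$. It suffices to bound $|\int\varphi\,d\mu|$ by $C(\int h+\Wb)$.

The numbers $\int_{\R^n}\int_\R\big(\fint_{Q_r(x)}\varphi(\cdot,t)\big)\,d\rho_{k,x}(t)\,dx$ converge to $\int\varphi\,d\mu$ as $k\to\infty$. By translation invariance of $dx$, the difference between the terms $k+1$ and $k$ is $2^{-n}\sum_e\int\!\int c^e\,d\omega^e\,dx$. Hence
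\begin{equation}\label{expand}
\left|\int\varphi\,d\mu\right|\leq\sum_k\int_{\R^n}\sum_{(c,\omega)}\left|\int_\R c\,d\omega\right|dx.
\end{equation}

Define
\[
b(R)=\lambda^2K(R)^{1/\sigma}\one_{\{K(R)>1\}},\qquad
\widetilde b(R)=\lambda^2\sum_v\fint_I\Big(\frac h{g^p}\Big)^{1/q}\one_{\{h>g^p\}}\,dt,
\]
where $h$ is evaluated at $(x+rv,t)$. Apply Lemmas \ref{lem:heavy} and \ref{lem:moderate} with $\kappa=2^i$ and $M=C(i+1)$ for a large integer $C$. Multiply by $2^{i/\sigma}$ and sum over $i\geq0$. Since $1<\sigma\leq q$, we obtain
\begin{equation}\label{bsum}
\ssum_Rb(R)\one_{\{a(R)>\alpha\}}+\ssum_R\widetilde b(R)\one_{\{1<a(R)\leq2^{P+1}\}}\lesssim\int h+\Wb.
\end{equation}
Fix the grid, $(k,x)$ and a coefficient pair. We claim that, with sums over the grid cells at $(k,x)$,
\begin{equation}\label{oneD}
\left|\int_\R c\,d\omega\right|\lesssim\sum_{a(R)>\alpha}\big(s(R)+b(R)\big)+\sum_{1<a(R)\leq2^{P+1}}\big(|\omega(I)|^2+\widetilde b(R)\big).
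\end{equation}
Together with \eqref{expand}, \eqref{bsum}, \eqref{variance} and Lemma \ref{lem:spread}, this gives \eqref{upper}.

\smallskip

\emph{Step 1: a single cell.} Since $c'=f$, \eqref{averaged} gives for every cell
\begin{equation}\label{supc}
\sup_{I^*}|c|+\int_{I^*}|c'|\lesssim\lambda+b(R)/\lambda.
\end{equation}
Let $1<a(R)\leq2^{P+1}$. Suppose that $R'=(j',k,x,I')$ is a cell with $I'\cap I\neq\emptyset$ and
\begin{equation}\label{partner}
|\omega(I)|\lesssim\rho(I\cap I'),\qquad|\omega(I)|\lesssim\lambda'=2^{j'}.
\end{equation}
We show that
\begin{equation}\label{onecell}
\left|\int_Ic\,d\omega\right|\lesssim(\lambda')^2+b(R')+s(R)+\widetilde b(R).
\end{equation}
Choose $t_*\in I\cap I'$. A point $t\in I$ divides $I$ into two parts; let $I_t$ be the part not containing $t_*$. By Fubini's theorem,
\[
\left|\int_Ic\,d\omega\right|\leq|c(t_*)|\,|\omega(I)|+\int_I|c'(t)|\,|\omega(I_t)|\,dt.
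\]
Since $\rho(I)\lesssim\lambda$, \eqref{inside} gives $\min\{\rho(I_t),\rho(I\setminus I_t)\}\lesssim m(t)$. Hence $|\omega(I_t)|\lesssim|\omega(I)|+m(t)$. If $t\notin I'$, then $I\setminus I_t\supset I\cap I'$. In this case \eqref{partner} bounds $|\omega(I_t)|$ by a multiple of $\rho(I\setminus I_t)$ as well as of $\rho(I_t)$, so that $|\omega(I_t)|\lesssim m(t)$. Thus
\[
\left|\int_Ic\,d\omega\right|\lesssim|\omega(I)|\Big(|c(t_*)|+\int_{I'}|c'|\Big)+\int_I|c'|\,m.
\]
The first term is $\lesssim(\lambda')^2+b(R')$ by \eqref{supc}. In the last term use \eqref{pointwise}, and separate the sets $\{h\leq g^p\}$ and $\{h>g^p\}$. As $g^{p-1}/r\sim\lambda/T$ and $m\leq\lambda$, this term is $\lesssim s(R)+\widetilde b(R)$. This proves \eqref{onecell}.

If $\omega(I)=0$, the same argument gives the bound $s(R)+\widetilde b(R)$, with no need for $R'$. Otherwise, let $i=i(R)$ be the largest integer with $2^i\leq2^{-n-P-1}|\omega(I)|$. Then $i\leq j$ and $2^i\sim|\omega(I)|$.

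\smallskip

\emph{Step 2: the case $p\leq2$.} Here $T_{j,k}$ is nondecreasing in $j$. Call a cell \emph{full} if $a(R)>1$. Then $\rho$-a.e.\ $t$ belongs to a full cell. This is clear for $p=2$. For $p<2$, the non-full intervals of level $j$ carry total mass $O(2^j(1+T_{j,k}^{-1}))$, which tends to zero as $j\to-\infty$.

For each such $t$, select the full cell of highest level containing it. The selected intervals are disjoint, and the selected cells satisfy $1<a(R)\leq2$. If $R$ is selected and $\omega(I)\neq0$, choose a grid cell $R'$ of level $i(R)$ with $I'\subset I$ and
\[
\rho(I')\geq\rho(I)\,|I'|/|I|>2^{j-1}2^{(i-j)(2-p)}\geq2^{i-1}.
\]
Then $R'$ is heavy, \eqref{partner} holds, and $\lambda'\sim|\omega(I)|$. Different cells $R$ give different cells $R'$. Summing \eqref{onecell} proves \eqref{oneD}.

\smallskip

\emph{Step 3: the case $p>2$.} Now $T_{j,k}$ is nonincreasing in $j$. In this step, the children of $(j,k,x,I)$ are the grid cells $(j+1,k,x,I')$ with $I'\subset I$. There are at most $2^P$ of them, and the parent of a full cell is full. A \emph{leaf} is a full cell with no full child, so it satisfies $1<a(R)\leq2^{P+1}$. A \emph{side cell} is a non-full cell with a full sibling. For $\rho$-a.e.\ $t$, the cell of level $j$ containing $t$ is full for very negative $j$ and is not full for large $j$. Hence the intervals of leaves and side cells partition $\R$ up to a $\rho$-null set.

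If $I'$ is the interval of a side cell with full sibling $R$, then $I'\subset I^*\setminus I$ and $\rho(I')\leq\lambda$. By \eqref{supc} and \eqref{outside},
\[
\left|\int_{I'}c\,d\omega\right|\lesssim\lambda\rho(I')+b(R)\lesssim s(R)+b(R).
\]
Each $R$ is used at most $2^P$ times.

If $R$ is a leaf with $\omega(I)\neq0$, let $R'$ be its ancestor (possibly $R$ itself) of the smallest level $j'\geq i(R)$ which has no other leaf among its descendants. Then $R'$ is full, \eqref{partner} holds, and different leaves give different cells $R'$. Either $j'=i(R)$, or $R'$ has a full sibling. By \eqref{outside}, in both cases
\[
(\lambda')^2\lesssim|\omega(I)|^2+s(R').
\]
Summing \eqref{onecell} again proves \eqref{oneD}, and hence \eqref{upper}.

\smallskip

\emph{Step 4: duality.} Let $\W(A\mu)<\Gamma<\infty$. By \eqref{upper} and homogeneity,
\[
\left|\int\varphi\,d\mu\right|\lesssim\Gamma\max\big\{\Gamma^{-1/p}\|\varphi\|_V,\ \Gamma^{-1/q}\|\varphi_t\|_{V'}\big\}.
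\]
Extend the functional $(\varphi,\varphi_t)\mapsto\int\varphi\,d\mu$ to $V\times V'$ by the Hahn--Banach theorem. Since $V$ is reflexive, we get $\mu=u_t+f$ with $\|u\|_V^p+\|f\|_{V'}^q\lesssim\Gamma$. Thus $\E(\mu)\lesssim\W(A\mu)$. By \eqref{scale}, $\E(\mu)\lesssim\E(\mu/A)\lesssim\W(\mu)$. \qed

\subsection{Proof of the lower bound in Theorem \ref{main}}

By Subsection \ref{app:smooth}, it suffices to prove that
\begin{equation}\label{lowersmooth}
\W(\mu)\lesssim\int H
\end{equation}
when $0\leq\mu\in C_c^\infty$ and $w_t=F_0+\dv F+\mu$, with $w,F_0,F,H$ as in Lemma \ref{lem:coef}. Fix $\varepsilon\in(0,1)$ and an integer $M\geq M_0(n,p)$, with $M_0$ large. We shall prove
\begin{equation}\label{lower}
\mathcal S(\mu)\lesssim M\varepsilon^{-N}\int h+(\varepsilon+2^{-\gamma M})\,\W(A\mu),
\end{equation}
where $A$ and the implied constant are independent of $\varepsilon$ and $M$.

For a cell $R$, let $\Phi(b)=\int_\lambda^{2\lambda}(b-y)_+\,dy$ and
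\[
\Delta(R)=2^{-n}\sum_e\Phi\big(\rho(I)+\omega^e(I)\big)-\Phi(\rho(I)).
\]
By the left side of \eqref{telescope},
\begin{equation}\label{Sform}
\mathcal S(\mu)=\ssum_R\Phi(\rho(I))\one_{\{k=0\}}+\ssum_R\Delta(R).
\end{equation}
Our basic tool is the identity
\begin{equation}\label{balance}
\omega([t_1,t_2])=c(t_2)-c(t_1)-\int_{t_1}^{t_2}f.
\end{equation}
Write $3I$ for the concentric triple of $I$. By \eqref{averaged} and \eqref{balance}, for each cell and coefficient pair there are $t_1,t_2$ such that
\begin{equation}\label{goodtimes}
3I\subset[t_1,t_2]\subset I^*,\qquad|\omega([t_1,t_2])|\lesssim\lambda\big(K(R)^{1/p}+K(R)^{1/q}\big).
\end{equation}

For $k=0$, use \eqref{goodtimes} with $\omega=\rho$. If $2^i<a(R)\leq2^{i+1}$ with $i\geq0$, then $K(R)\gtrsim2^{i\sigma}$ and $\Phi(\rho(I))\lesssim2^i\lambda^2$. So the first sum in \eqref{Sform} is at most
\[
C\sum_{i\geq0}2^i\sum_gg^p\,|\{Ch>2^{i\sigma}g^p\}|\lesssim\int h.
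\]

For the second sum, put $d(R)=\max_e|\omega^e(I)|$, and let $(c,\omega)$ be a pair attaining the maximum. We have $0\leq\Phi''\leq1$ and $|\Phi(b)-\lambda b|\lesssim\lambda^2$. Therefore
\[
\Delta(R)\lesssim\min\{d(R)^2,\lambda^2\}.
\]
The function $\Phi$ vanishes on $[0,\lambda]$ and is affine on $[2\lambda,\infty)$. Hence we need only consider cells with
\begin{equation}\label{relevant}
a(R)>2^{-n},\qquad d(R)>0,\qquad d(R)\geq\rho(I)-2\lambda.
\end{equation}
We divide them into three families.

\smallskip

\emph{Family 1: $a(R)>2^M$.} Lemma \ref{lem:heavy} accounts for the cells with $K(R)>1$, so assume $K(R)\leq1$. By \eqref{relevant}, \eqref{balance} and \eqref{averaged}, one endpoint $t_0$ of $I$ satisfies $|c(t_0)|\geq2^{M-3}\lambda$. By \eqref{pointwise}, $h(x,t_0)>g^p$. Thus the generations $k<M$ contribute $\lesssim M\int h$.

By \eqref{averaged}, on each side of $t_0$ there is a time within distance $T$ at which $|c|\lesssim\lambda$. Then \eqref{balance} and $|\omega|\leq2^n\rho$ show that $(x,t_0)\in Y_{j,k}^{M-n-5}$. By \eqref{star} and Lemma \ref{lem:fork}, the generations $k\geq M$ contribute $\lesssim2^{-\gamma M}\Wb$.

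\smallskip

\emph{Family 2: $a(R)\leq2^M$ and $d(R)>\varepsilon\lambda$.} By \eqref{balance}, either $\int_I|f|>\varepsilon\lambda/3$, or $|c|>\varepsilon\lambda/3$ at an endpoint $t_0$ of $I$. In the first case $K(R)\gtrsim\varepsilon^q$. In the second case $h(x,t_0)\gtrsim\varepsilon^pg^p$. Lemmas \ref{lem:heavy} and \ref{lem:moderate} bound the contribution by the right side of \eqref{lower}.

\smallskip

\emph{Family 3: $d=d(R)\leq\varepsilon\lambda$.} By \eqref{relevant}, $2^{-n}<a(R)\leq3$. We work with a fixed grid and fixed $(k,x)$. Define $i\leq j$ by $2^{i-1}<d/\varepsilon\leq2^i$, and let $\eta=2^{-n-4}$. Note that $4\eta d<\rho(I)/4$.

We assign to $R$ a heavy grid cell $R'=(j',k,x,I')$, with $I'$ and $I$ nested and $\rho(I')\sim\rho(I)$, such that
\begin{equation}\label{dichotomy}
\text{either}\quad d^2\lesssim\varepsilon s(R'),\qquad\text{or}\quad j'=i\ \text{ and }\ K(R')\gtrsim\varepsilon^N.
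\end{equation}
Given $R'$, the relation $\rho(I')\sim\rho(I)\sim2^j$ leaves boundedly many possibilities for $j$. For each $j$ it leaves boundedly many possibilities for $I$. So the assignment has bounded multiplicity. Since $d\leq2^i$, Lemmas \ref{lem:spread} and \ref{lem:heavy} then bound the contribution of Family 3 by the right side of \eqref{lower}.

Suppose first that $p\geq2$. For $i\leq l\leq j$, let $R_l$ be the grid cell of level $l$ whose interval $I_l$ contains $I$. Then $R_l$ is heavy and $I_{l-1}\subset I_l^*$. Consider the inequalities
\begin{equation}\label{leak}
\rho(I_l^*\setminus I_l)\leq\eta\,d\,2^{(i-l)/2},\qquad i\leq l\leq j.
\end{equation}
If they all hold, then $\rho(I_i^*\setminus I)\leq4\eta d$. Hence $|\omega([t_1,t_2])|\geq d/2$ whenever $I\subset[t_1,t_2]\subset I_i^*$. By \eqref{goodtimes}, $K(R_i)\gtrsim\varepsilon^N$, and we take $R'=R_i$. Otherwise, let $l$ be the largest index for which \eqref{leak} fails, and take $R'=R_l$. Then $\rho(I_l\setminus I)\leq4\eta d$, and \eqref{outside} gives
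\[
s(R')\gtrsim2^l\,d\,2^{(i-l)/2}\geq2^id\geq d^2/\varepsilon.
\]

Suppose now that $p<2$. If $\rho(I^*\setminus I)>\eta d$, then \eqref{outside} gives $s(R)\gtrsim\lambda d\geq d^2/\varepsilon$, and we take $R'=R$. Otherwise, remove from each end of $I$ an interval of $\rho$-mass $\eta d$, and let $I_0$ be the remaining interval. By \eqref{inside}, $m\geq\eta d$ on $I_0$. If $|I_0|>T_{i,k}$, then
\[
s(R)\gtrsim\lambda d\,\frac{T_{i,k}}{T_{j,k}}\sim2^id\,2^{(j-i)(p-1)}\geq d^2/\varepsilon,
\]
and again we take $R'=R$. If $|I_0|\leq T_{i,k}$, let $R'$ be a grid cell of level $i$ whose interval $I'\subset I$ contains at least half the mass of $I_0$. Then $\rho(I')\geq\rho(I)/4$, so $R'$ is heavy. Also, $I_0\subset3I'$ and $(I')^*\subset I^*$. Whenever $3I'\subset[t_1,t_2]\subset(I')^*$, the symmetric difference of $[t_1,t_2]$ and $I$ has $\rho$-mass at most $3\eta d$. Hence $|\omega([t_1,t_2])|\geq d/2$, and \eqref{goodtimes} gives $K(R')\gtrsim\varepsilon^N$. This establishes \eqref{dichotomy}, and hence \eqref{lower}.

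\smallskip

\emph{Absorption.} Since $\mu$ has a bounded density, $a^\pm\leq T\|\mu\|_\infty$ in Definition \ref{def:W}. So $X_\mu(\lambda,r)$ and $D_\mu(\lambda,r)$ vanish unless $\lambda^{p-1}<r^p\|\mu\|_\infty$. Both are at most $\|\mu\|_1$. Thus $\W(\mu)\lesssim\|\mu\|_1\|\mu\|_\infty^{q-1}$, and
\[
\Theta=\sup_{b\geq1}b^{-N}\W(b\mu)<\infty.
\]
By Lemma \ref{lem:tele}, $\W(b\mu)\lesssim\mathcal S(Ab\mu)$. Apply \eqref{lower} after multiplying $\mu,w,F_0,F$ by $Ab$. We obtain
\[
\Theta\leq CM\varepsilon^{-N}\int H+C(\varepsilon+2^{-\gamma M})\,\Theta,\qquad C=C(n,p).
\]
Choose $\varepsilon$ small and $M$ large, depending only on $n$ and $p$. Then $\W(\mu)\leq\Theta\lesssim\int H$. This proves \eqref{lowersmooth}, and completes the proof of Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{thm:cap}}

By Young's inequality,
\[
\int\varphi\,d\mu\leq\|\varphi\|_V^p+\|\varphi_t\|_{V'}^q+\E(\mu).
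\]
Let $\mu$ be supported in $E$, with $\W(\mu)\leq\mu(E)$. Apply this inequality to $b\mu$, $0<b\leq1$. By Theorem \ref{main} and \eqref{scale},
\[
b\mu(E)\leq\capa_p(E)+Cb^\sigma\mu(E).
\]
A small $b$ gives $\mu(E)\lesssim\capa_p(E)$.

Conversely, let $\Gamma=\capa_p(E)>0$. In $V\times V'$, the convex set
\[
\mathcal C=\{(\varphi,\varphi_t):\varphi\in C_c^\infty,\ \varphi\geq\one_E\}
\]
is disjoint from the open convex set $\mathcal O=\{(w,f):\|w\|_V^p+\|f\|_{V'}^q<\Gamma\}$. Hence there is a continuous linear functional which is at most $\Gamma$ on $\mathcal O$ and has infimum $\Gamma$ on $\mathcal C$. It defines a distribution $\mu=u_t+f$ with $\|u\|_V^p\leq\Gamma$ and $\|f\|_{V'}^q\leq\Gamma$.

The set $\mathcal C$ is stable under addition of nonnegative test functions. So $\mu$ is a positive Radon measure, and $\mu(E)=\Gamma$. For a small $b=b(n,p)$, monotonicity and Theorem \ref{main} give
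\[
\W(b\mu|_E)\leq\W(b\mu)\leq Cb^\sigma\Gamma\leq b\mu(E).
\]
Thus $b\mu|_E$ is admissible and has mass $b\Gamma$.

For the last assertion, let $\mu\neq0$ be supported in $E$, with $\W(\mu)<\infty$. Then $\W(b\mu)\lesssim b^\sigma\W(\mu)$ for $b\leq1$, so a small multiple of $\mu$ is admissible. \qed

\subsection{Proof of Theorem \ref{thm:pde}}

Write $\mathcal Au=-\dv(|\nabla u|^{p-2}\nabla u)+|u|^{p-2}u$. Then $\|\mathcal Au\|_{V'}^q=\|u\|_V^p$. If $u\in V$ solves \eqref{pde}, Theorem \ref{main} gives $\W(\mu)\lesssim\E(\mu)\leq2\|u\|_V^p$.

Conversely, let $\W(\mu)<\infty$, and write $\mu=w_t+f$ with $w\in V$ and $f\in V'$. We use the following standard result \cite[Chapter 3, Lemma 1.1 and Theorem 1.1]{Li}. If $L$ is a closed, densely defined linear operator from $V$ to $V'$ such that $L$ and $L^*$ are nonnegative, and $\mathcal B:V\to V'$ is bounded, monotone, hemicontinuous and coercive, then $L+\mathcal B$ is surjective.

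By Subsection \ref{app:skew}, this applies to $L=\partial_t$ and $\mathcal Bz=\mathcal A(z+w)$. We obtain $z\in V$ with $z_t+\mathcal A(z+w)=f$, so that $u=z+w$ solves \eqref{pde}. Since $\langle z_t,z\rangle=0$, we have $\langle\mathcal Au,u-w\rangle=\langle f,u-w\rangle$. Young's inequality gives
\[
\|u\|_V^p\lesssim\|w\|_V^p+\|f\|_{V'}^q.
\]
The difference of two solutions has its time derivative in $V'$. So uniqueness follows from the same identity and the strict monotonicity of $\mathcal A$. Taking the infimum over $(w,f)$ gives $\|u\|_V^p\lesssim\E(\mu)\lesssim\W(\mu)$. \qed

\section{Appendix}\label{sec:app}

We collect here two routine arguments used above.

\subsection{Reduction to smooth measures}\label{app:smooth}

Assume \eqref{lowersmooth}, and let $\mu=u_t-F_0-\dv F$ be a positive Radon measure with
\[
\Gamma=\int\big(|u|^p+|\nabla u|^p+|F_0|^q+|F|^q\big)<\infty.
\]
We show that $\W(\mu)\lesssim\Gamma$.

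Convolve all the functions and $\mu$ with a standard mollifier. This does not increase $\Gamma$. For fixed $(\lambda,r)$, it replaces $a^\pm$ by their mollifications, which converge to $a^\pm$ a.e. Since the inequalities in Definition \ref{def:W} are strict, Fatou's lemma shows that it suffices to treat the mollified measure. We may thus assume that all the functions are smooth and that $u$ tends to zero at infinity.

Take smooth compactly supported cutoffs $0\leq\chi(x),\zeta(t)\leq1$, equal to $1$ on large sets. We require that $|\nabla\chi|\leq1$, that $|\zeta'|\leq2$, and that $\zeta'$ be supported in two unit intervals. Then
\[
(\chi\zeta u)_t=\chi\zeta\mu+\big(\chi\zeta F_0-\zeta\nabla\chi\cdot F+\chi\zeta'u\big)+\dv(\chi\zeta F).
\]
For fixed $\chi$, the norm $\|\chi\zeta'u\|_{L^q}$ tends to zero as the two intervals move to infinity. By \eqref{lowersmooth} and Fatou's lemma, $\W(\chi\mu)\lesssim\Gamma$. Letting $\chi\to1$ gives $\W(\mu)\lesssim\Gamma$.

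\subsection{The time derivative}\label{app:skew}

Let $L=\partial_t$, with domain $\{z\in V:z_t\in V'\}$. This operator is closed and densely defined. We claim that $\langle z_t,z\rangle=0$ on its domain.

Mollifications converge in the graph norm, so we may assume that $z$ is smooth, $z\in L^p$ and $z_t\in L^q$. For a.e.\ $x$, the function $z(x,\cdot)^2$ has an integrable derivative. Its limits at $\pm\infty$ vanish, because $z(x,\cdot)\in L^p(\R)$. Hence $\int zz_t\,dx\,dt=0$.

Finally, testing with $C_c^\infty$ functions shows that every $z$ in the domain of $L^*$ lies in the domain of $L$, with $L^*z=-z_t$. So $\langle L^*z,z\rangle=0$ as well.

\end{document}
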